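\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}
\def\Q{\mathbb Q}\def\F{\mathbb F}
\def\CP{\mathbb{CP}}\def\RP{\mathbb{RP}}
\def\cA{\mathcal A}\def\cM{\mathcal M}\def\cO{\mathcal O}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\re}{Re}

\title[Links of terminal quotient singularities are not exactly fillable]
{$(S^{2n-1}/G,\xi_{std})$ is not exactly fillable when $\C^n/G$ is terminal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Zhou's conjecture that the link of an isolated terminal quotient singularity has no exact, symplectically aspherical or Calabi--Yau filling. We also show that $(S^5/\Z_k,\xi_{std})$ is exactly fillable for every $k\ge 4$.
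\end{abstract}
\maketitle

\section{Introduction}
A contact manifold can bound a symplectic manifold in several senses, and the resulting classes are nested:
$$\{\text{Weinstein fillable}\}\subseteq\{\text{exactly fillable}\}\subseteq\{\text{strongly fillable}\}.$$
Links of isolated singularities are natural test cases for the second inclusion. A resolution gives a strong filling, and a smoothing, when there is one, gives an exact filling. Let $G\subset U(n)$ be a nontrivial finite group acting freely on $S^{2n-1}$. For $n\ge3$ the singularity $\C^n/G$ has no smoothing, by Schlessinger \cite{Sch}, and one may ask whether its link $(S^{2n-1}/G,\xi_{std})$ has any exact filling.

Eliashberg conjectured that it has none when $G=\{\pm1\}$. Zhou \cite{Z1} proved this when $n$ is not a power of $2$, and Ghiggini and Niederkr\"uger \cite{GN} gave a different proof for odd $n$. Zhou also conjectured in \cite{Z1} that the link of every \emph{terminal} quotient singularity has neither a symplectically aspherical filling nor a Calabi--Yau filling, that is, a strong filling $W$ with $c_1(W)=0$ in $H^2(W;\Q)$. The strongest results so far are in \cite{Z2}. That paper settles Eliashberg's conjecture. It also rules out exact fillings of terminal links when $n=3$, when $n$ is odd and $G$ has an even number of conjugacy classes, and for certain families of cyclic groups and of subgroups of $SU(2)$. We prove the conjecture in full.

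\begin{theorem}\label{thm:main}
If $\C^n/G$ is an isolated terminal singularity and $G\ne1$, then $(S^{2n-1}/G,\xi_{std})$ has no symplectically aspherical filling and no Calabi--Yau filling. In particular, it is not exactly fillable.
\end{theorem}

If $g\ne1$ has eigenvalues $e^{2\pi i\theta_j}$ with $0<\theta_j<1$, put $\age(g)=\sum\theta_j$, and put $\age(1)=0$. By the Reid--Tai criterion, terminal means that
$$a:=\min_{g\ne1}\age(g)>1.$$
For $\Z_k$ acting by scalars, the theorem therefore covers all $2\le k<n$. This removes the conditions on $k$ and on the digits of $n$ in \cite[Theorem 1.2]{Z1}. The proof has two parts.

Symplectic part: following \cite{Z2}, we filter the Floer complex of an exact filling $W$ by rational Conley--Zehnder indices. Comparing this filtration with Seidel's $u$-connection \cite{Se} forces $c_1(W)=0$. We then study planes asymptotic to a shortest contractible orbit that pass through a given surface in $W$, in the spirit of \cite{McD,GN}. A cyclic subgroup $K\subset G$ acts on these planes by rotation. We perturb the equation so that they form a compact surface with a free $K$-action. Its boundary shows that a loop in $S^{2n-1}/G$ which bounds in $W$ has trivial transfer to $K$.

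Topological part: $W$ is simply connected by \cite{Z2}, so all these transfers vanish. This leaves only $G\cong SL_2(\F_5)$. For this group the same argument with $4$-manifolds in place of surfaces works unless $n=4$. That last case is excluded by Smith theory for Floer cohomology \cite{SZ}.

It is natural to hope that, as in Schlessinger's theorem, the condition $n\ge3$ alone is enough. This is false.

\begin{theorem}\label{thm:exist}
Let $\Z_k$ act on $\C^3$ by scalars. For every $k\ge4$, $(S^5/\Z_k,\xi_{std})$ has an exact filling diffeomorphic to the disk bundle of $\cO(-k)\to\CP^2$.
\end{theorem}

These links have no Weinstein filling \cite[\S1.2]{Z2}. The construction uses a holomorphic foliation of $\CP^2$ with no invariant closed current. The two theorems decide the exact fillability of $S^5/\Z_k$ for every $k$ except $k=3$, which we leave open.

\section{Proof of Theorem \ref{thm:main}}
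Throughout this section $Y=S^{2n-1}/G$ and $a>1$. Fillings are connected, and coefficients are in $\Z$ unless indicated. We write $(g)$ for the conjugacy class of $g$ and $Z(g)$ for its centralizer. The theorem follows from three propositions.

\begin{proposition}\label{prop:rational}
Let $W$ be a strong filling of $Y$.
\begin{enumerate}
\item If $W$ is Calabi--Yau, then $H^2(W;\Q)=0$.
\item If $W$ is exact and simply connected, then $c_1(W)=0$, and $\dim H^j(W;\Q)$ is the number of classes $(g)$ with $2\age(g)=j$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:transfer}
Let $W$ be an exact filling of $Y$ with $c_1(W)=0$, and let $K\subset G$ be cyclic. Let $f:(\Sigma,\partial\Sigma)\to(W,Y)$ be a smooth map from a compact oriented manifold of dimension $\ell$, where $2\le\ell\le2a-2$. Then $f_*[\partial\Sigma]$ is killed by
$$H_{\ell-1}(Y)\longrightarrow H_{\ell-1}(G)\xrightarrow{\ \mathrm{transfer}\ }H_{\ell-1}(K).$$
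\end{proposition}

\begin{proposition}\label{prop:ico}
If $n=4$ and $G\cong SL_2(\F_5)$, then $Y$ has no simply connected exact filling.
\end{proposition}

We also use the following theorem of Zhou \cite[\S1.2]{Z2}: for terminal $\C^n/G$, the map $\pi_1(Y)\to\pi_1(W)$ is onto for every strong filling $W$, and every exact filling is simply connected.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $W$ is aspherical, then $[\omega]=0$, because $\pi_1(W)$ is finite and so spheres span $H_2(W;\Q)$. If $W$ is Calabi--Yau, then $[\omega]=0$ by Proposition \ref{prop:rational}. Since $H^1(Y;\R)=0$, in both cases $W$ is an exact filling. Hence $W$ is simply connected and $c_1(W)=0$. The restriction of $c_1(W)$ to $H^2(Y)=\mathrm{Hom}(G,U(1))$ is the determinant. So $G\subset SU(n)$, all ages are integers, and $a\ge2$.

By Proposition \ref{prop:transfer} with $\ell=2$, the transfer $H_1(G)\to H_1(K)$ vanishes for every cyclic $K$. We claim that $H_1(G)=0$. Let $P$ be a Sylow $p$-subgroup. The transfer to $P$ is injective on the $p$-part of $H_1(G)$, so it is enough to show that transfers to cyclic subgroups detect $H_1(P)$. The group $P$ is cyclic or generalized quaternion \cite[Chapter 5]{Wolf}, and the first case is trivial. In the second, write $P=\langle x,y\rangle$, where $x$ has order $2m$, $y^2=x^m$ and $yxy^{-1}=x^{-1}$. The nonzero classes in $H_1(P)$ are those of $x$, $y$ and $xy$. The transfer to $\langle x\rangle$ sends $y$ and $xy$ to $y^2\ne1$. The element $x$ permutes the $m$ cosets of $\langle y\rangle$ transitively, so the transfer to $\langle y\rangle$ sends $x$ to $x^m\ne1$. This proves the claim.

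By a theorem of Zassenhaus \cite[\S6.2]{Wolf}, the only nontrivial perfect group acting freely and linearly on a sphere is $SL_2(\F_5)$. Each of its elements is conjugate to its inverse, and $\age(g)+\age(g^{-1})=n$ for $g\ne1$. Hence $\age(g)=a=n/2$ for all $g\ne1$. By Proposition \ref{prop:ico}, $a\ge3$.

Now take $\ell=4$, and let $K\cong\Z_5$ be a Sylow subgroup. Every class in $H_4(W,Y)$ is represented by a manifold, and the transfer to $K$ is injective on the $5$-part of $H_3(Y)=\Z_{120}$. So the kernel of $H_3(Y)\to H_3(W)$ has order prime to $5$. A class $\chi\in H^3(Y;\Q/\Z)$ of order $5$ therefore extends to $W$. Let $\chi'\in H^4(Y)$ be its Bockstein. Then $\chi\cup(\chi')^{a-1}$ extends to $W$, so it vanishes on $[Y]$. But $\chi$ pulls back to a nonzero class on the lens space $S^{2n-1}/K$, where this product is nonzero on the fundamental class. This is a contradiction.
\end{proof}

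It remains to prove the three propositions.

\subsection{Setup of symplectic cohomology}\label{ss:setup}
Let $\alpha$ be the Morse--Bott contact form on $Y$ with Reeb flow $z\mapsto e^{2\pi it}z$, and let $R_\alpha$ be its Reeb field. A loop lies in the \emph{sector} $(g)$ if it has a lift with $g\tilde x(t+1)=\tilde x(t)$. The trivialization $(dz_1\wedge\dots\wedge dz_n)^{\otimes|G|}$ defines rational Conley--Zehnder indices \cite{McL}. After a Morse perturbation, the least index in the sector $(g)$ is $n+1-2\age(g)$, and it occurs on the family of shortest orbits \cite[Theorem 2.6]{MR}. (Conventions may differ by $g\leftrightarrow g^{-1}$, which affects nothing below.) Thus every Reeb orbit satisfies
\begin{equation}\label{eq:sft}
\mu_{CZ}+n-3\ge2a-2>0.
\end{equation}

After rescaling, write $\widehat W=W\cup[1,\infty)_r\times Y$, with Liouville form $r\alpha$ on the end. Sets of the form $\{r\le c\}$ are understood to contain $W$. Our Hamiltonians $H$ vanish on $\{r\le5\}$ and have a generic slope $b>0$ at infinity. They are small perturbations of radial functions of one of two shapes.
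\begin{enumerate}
\item \emph{Convex}: the slope increases from $0$ to $b$.
\item \emph{V-shaped}: the slope decreases to $-b$, stays there, and then increases to $b$. The middle stretch is so long that the orbits of negative action are exactly those in the last stretch.
\end{enumerate}
Here the action is $\cA(x)=-\int x^*(r\alpha)+\int H$, and the perturbation makes the orbits of negative action nondegenerate. We put $|x|=n-\mu_{CZ}(x)\in\Q$. The words \emph{even} and \emph{odd} refer to the usual $\Z_2$-grading. Floer cylinders have their input at $s=+\infty$, so the differential increases action.

Let $C(H)$ be the Floer complex generated by the orbits of negative action. Its cohomology is denoted by $HF^*_+(b)$ for convex $H$ and by $HF^*(-b,b)$ for V-shaped $H$. There are exact sequences
\begin{gather}
H^*(W)\to HF^*(b)\to HF^*_+(b)\xrightarrow{\ \delta\ }H^{*+1}(W),\label{eq:les}\\
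HF^*(-b)\to HF^*(b)\to HF^*(-b,b)\to HF^{*+1}(-b).\label{eq:rfh}
\end{gather}
The image of $\delta$ is an ideal. The $H^0$-component of $\delta$ counts Floer planes through a point $q\in\{r=4\}$, for which we set $|q|=\cA(q)=0$; see \cite[\S2]{Z1}. The first map in \eqref{eq:rfh} is a continuation map and factors through $H^*(W,Y)\to H^*(W)$; see \cite{CFO}. For a Calabi--Yau filling we use only \eqref{eq:les}, over the Novikov field and with the quantum product \cite{MR}, \cite[\S8]{Z0}.

Sometimes we need the full complex $CF(H)$ of a convex $H$. We then add, after all other choices, a very small autonomous Morse function on $\{r\le5\}$ with a unique minimum. This does not change the counts between orbits of negative action.

We stretch the neck along $\{r=2\}$ as follows. Fix a smooth positive function $h$ with $h(x)=1/|x|$ for $|x|\ge1$. For $R\ge0$, let $J^R$ be a compatible almost complex structure on $\{r\le5\}$, independent of $R$ outside $\{1\le r\le3\}$, and given on that set by
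\begin{equation}\label{eq:neck}
J^R|_{\xi_{std}}=i,\qquad J^R\partial_r=e^Rh\big(e^R(r-2)\big)R_\alpha.
\end{equation}
The neck has length about $2R$, and $J^R=J^\infty$ wherever $|r-2|\ge e^{-R}$. An \emph{upper curve} is a Floer cylinder or plane in $\{r>2\}$ for $J^\infty$, possibly with negative punctures asymptotic to Reeb orbits. If its output is $y$, its input is $x$ and its punctures have periods $T_i$, then its energy is
\begin{equation}\label{eq:energy}
\cA(y)-\cA(x)-2\sum T_i.
\end{equation}
By \eqref{eq:sft}, each puncture, with its position left free, lowers the expected dimension by at least $2a-2$. We choose the data on $\{r>5\}$ generically, so that upper curves are regular.

The next two lemmas are versions of arguments in \cite{Z1,Z2,GZ}. Consider Floer equations parametrized by a compact manifold with corners $P$, as in the definition of the differential or of the equivariant operations, all using $J^R$ on $\{r\le5\}$. Let $x$ be an orbit of negative action, and let $y$ be another such orbit or, in the non-equivariant case, the point $q$. Put $D=\dim P+|y|-|x|$, and subtract $1$ if solutions are taken modulo translation. This is the dimension of the space of solutions that miss $W$.

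\begin{lemma}\label{lem:neck}
Fix an energy bound, which is automatic if $W$ is exact, and let $R$ be large. If some solution with input $x$ and output $y$ meets $W$, then $D\ge2a-2$. If some solution sends a marked point, whose position is prescribed by the parameter, into $W$, then $D\ge2a$.
\end{lemma}
\begin{proof}
Let $R\to\infty$ and apply SFT compactness \cite{BEHWZ}, as in \cite{BO,Z1}. Follow the limit from the output towards the input. Suppose that a nontrivial upper curve starts at $q$ or at an orbit of negative action. Its end at $s=+\infty$ cannot be a constant, a negative puncture or an orbit of nonnegative action, since then \eqref{eq:energy} would not be positive. (In equivariant families, \eqref{eq:energy} holds up to an arbitrarily small error, which does no harm.) For the same reason there are no nonconstant bubbles in $\{r>2\}$. So the upper part of the limit is a chain of upper curves joining $y$ to $x$.

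If the solutions meet $W$, the chain has a puncture, and regularity gives $D-(2a-2)\ge0$. In the second case there is a puncture at the marked point, which costs two more dimensions.
\end{proof}

Let $d_0$ be the part of the differential of $C(H)$ that counts cylinders missing $W$. It has degree one and preserves sectors, so $(C(H),d_0)=\bigoplus_{(g)}C_{(g)}$.

\begin{lemma}\label{lem:model}
Given $L>0$, the following hold for large $b$ and then large $R$.
\begin{enumerate}
\item If $H$ is convex, then $H^j(C_{(g)})=H_{2\age(g)-1-j}(Z(g))$ for $j\ge-L$, with any coefficients. The rational cohomology of $C_{(g)}$ is spanned by an odd class $e_g$ of degree $2\age(g)-1$ and an even class of degree less than $-L$.
\item The count of planes through $q$ that miss $W$ takes the value $\pm|G|$ on $e_1$.
\item If $H$ is V-shaped and $|j|\le L$, then $H^j(C_{(g)})$ is zero or is $H_i(Z(g))$ for some $i>0$.
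\end{enumerate}
\end{lemma}
\begin{proof}
Lift the data on $\{r\ge1\}$ to $\C^n$ and extend them $G$-invariantly over the ball. Let $\widetilde C_g$ be the negative action Floer complex of paths with $g\tilde x(t+1)=\tilde x(t)$. The proof of Lemma \ref{lem:neck} applies to it, with compactness applied to $|G|$-fold iterates. Rigid strips have $D=0$, so they miss the ball. Hence $\widetilde C_g$ is a complex of free $Z(g)$-modules, and $C_{(g)}=\widetilde C_g\otimes_{Z(g)}\Z$.

A quadratic Hamiltonian shows that the $g$-twisted Floer cohomology of $\C^n$ at a generic slope $c$ is a single even copy of $\Z$. Its degree is $2\age(g)$ for small $c>0$, and tends to $\mp\infty$ as $c\to\pm\infty$. The group $Z(g)$ acts trivially on it, since the centralizer of $g$ in $U(n)$ is connected. By the twisted versions of \eqref{eq:les} and \eqref{eq:rfh}, $H^*(\widetilde C_g)$ consists of two copies of $\Z$. One is even and has very negative degree. The other is odd, and has degree $2\age(g)-1$ in the convex case and very large degree in the V-shaped case. The spectral sequence $H_i(Z(g);H^j(\widetilde C_g))\Rightarrow H^{j-i}(C_{(g)})$ gives (1) and (3).

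For any $b>1$, the unit of $H^*(\C^n)$ dies at slope $b$. So the count of planes through a point of $\{r=4\}\subset\C^n$ equals $1$ on a generator of $H^{-1}(\widetilde C_1)$. These planes miss the ball, again because $D=0$. Summing over the $|G|$ lifts of $q$ gives (2).
\end{proof}

\subsection{Vanishing of symplectic cohomology and of the first Chern class}

\begin{proof}[Proof of Proposition \ref{prop:rational}(1)]
Work over the Novikov field $\Lambda$, and weight a curve of energy $E$ by $T^E$. Consider the complex $C(H)\oplus\Lambda q$ for convex $H$, whose differential includes the planes through $q$. Rigid curves have $D=0$, because $c_1(W)$ is torsion. By Lemma \ref{lem:neck}, given $E_0$, for large $R$ the differential agrees modulo $T^{E_0}$ with the part that counts curves missing $W$.

The entries of that part are integer multiples of $T^{\cA(y)-\cA(x)}$. So its nonzero minors have valuation bounded independently of $R$, and for large $E_0$ the same minors of the full differential are nonzero. Hence passing to the full differential does not increase the dimension of the cohomology in any degree. By Lemma \ref{lem:model} and $a>1$, the cohomology vanishes in degrees $0$ and $1$. Vanishing in degree $0$ shows that $1$ lies in the image of $\delta$, so $\delta$ is onto. Vanishing in degree $1$ shows that $HF^1_+(b)=0$. Therefore $H^2(W;\Lambda)=0$.
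\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rational}(2)]
We use rational coefficients and a convex $H$. Fix $M>n+1$, and take $L=2M+2$ in Lemma \ref{lem:model}.

\textbf{Step 1:} \emph{The connection.} Extend the trivialization of $(\det T\widehat W)^{\otimes|G|}$ over $\{r\ge1\}$ to a generic section. Let $\Omega$ be $1/|G|$ times its zero set. This is a rational cycle in $W$ dual to $c_1(W)$, and a cylinder $v$ with input $x$ and output $y$ has index $|y|-|x|+2v\cdot\Omega$.

Consider the $S^1$-equivariant complex $(CF(H)[u]/u^M,d_{eq})$. Let $\lambda$ count the same curves as $d_{eq}$, with the weights $v\cdot\Omega$. Seidel \cite[\S\S5--6]{Se} constructs an even $u$-linear operator $\iota$ with
$$d_{eq}\iota-\iota d_{eq}=u\lambda.$$
The coefficient of $u^j$ in $\iota$ counts solutions of $2j$-dimensional families of Floer equations that send a marked point to $\Omega$. Let $\deg$ multiply $u^jx$ by its total degree $2j+|x|$. The index formula gives $[\deg,d_{eq}]=d_{eq}-2\lambda$. So $\Gamma=\frac u2\deg-\iota$, which is half of Seidel's $u$-connection, satisfies
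\begin{equation}\label{eq:gamma}
\Gamma d_{eq}=d_{eq}\big(\Gamma+\tfrac u2\big).
\end{equation}
For action reasons, $\Gamma$ preserves the subcomplex of constant orbits. On the cohomology $H^*(W)[u]/u^M$ of that subcomplex it is $\frac u2\deg-c_1(W)\cup$, by \cite[\S2]{Se}. The product here is the ordinary one, since $W$ is exact.

\textbf{Step 2:} \emph{The filtration.} Filter the quotient $C(H)[u]/u^M$ by total degree. By Lemma \ref{lem:neck}, $d_{eq}$ raises total degree by at least $1$, and its terms that meet $W$ raise it by more than $1$. By the same lemma, $\iota$ raises total degree by at least $2a>2$.

Refine the filtration by powers of $u$. The associated graded differential is then $d_0$, which has no even cohomology in total degrees $\ge-2$. So each $e_g$ extends to a $d_{eq}$-cocycle, still called $e_g$, whose terms have total degree at least $2\age(g)-1$. Moreover, by induction on the filtration, an odd cocycle whose terms have total degree greater than $\kappa$ is cohomologous to a combination of those $u^je_g$ with $2j+2\age(g)-1>\kappa$.

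Put $E=H^{even}(W)$ and $z_g=\delta(e_g)\in E[u]/u^M$. By Lemma \ref{lem:neck}, no rigid plane through $q$ has an input of degree greater than $-1$, and those with an input of degree $-1$ miss $W$. By Lemma \ref{lem:model}(2), $z_1|_{u=0}$ is therefore invertible in $H^*(W)$. Hence the non-equivariant map $\delta$ is onto, $SH^*(W;\Q)=0$, and the classes $z_g|_{u=0}$ span $E$. Lift the $z_g$ to $E[[u]]$. They generate it over $\Q[[u]]$.

All terms of the cocycle $(\Gamma+\frac u2)e_g-\age(g)ue_g$ have total degree greater than $2\age(g)+1$. Applying $\delta$ and \eqref{eq:gamma}, we obtain
\begin{equation}\label{eq:zg}
\Gamma z_g=\age(g)\,uz_g+\sum_{j+\age(g')>1+\age(g)}c_{j,g'}\,u^jz_{g'}.
\end{equation}
This holds in $E[[u]]$, because an error divisible by $u^M$ can be absorbed into the sum.

\textbf{Step 3:} \emph{The first Chern class.} For $\kappa\in\frac1{|G|}\Z$, let $V^\kappa\subset E((u))$ be the $\Q[[u]]$-module generated by the $u^jz_g$ with $j+\age(g)\ge\kappa$. This filtration is decreasing, exhaustive and separated. Put $\nabla=u^{-1}\Gamma$. By \eqref{eq:zg},
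$$(\nabla-\kappa)V^\kappa\subset V^{>\kappa}.$$
So a nonzero vector killed by a power of $\nabla$ lies in $V^0\setminus V^{>0}$. Now $\nabla^j1=(-c_1(W)/u)^j$, which vanishes for large $j$. Hence $1\in V^0$, and so $\nabla1\in V^{>0}$. But $\nabla1$ is also killed by a power of $\nabla$, so $\nabla1=0$. Thus $c_1(W)$ is torsion. It vanishes because $W$ is simply connected.

It follows that $d=d_0$ on $C(H)$ and that $\delta$ has degree one. For $j\ge-1$ and large $b$ we have $HF^j(b)=SH^j(W)=0$, since raising the slope only adds generators of very negative degree. So $\delta$ is an isomorphism in these degrees, and Lemma \ref{lem:model}(1) gives the Betti numbers.
\end{proof}

\subsection{Vanishing of the transfer}
Proposition \ref{prop:transfer} needs a moduli space that is both regular and symmetric. We use two devices. First, the almost complex structure depends on finitely many integrals over the curve. This lets us perturb a symmetric component of a broken curve whenever the broken curve as a whole is not symmetric. Second, the length of the neck tends slowly to infinity along the end of the domain. Cylinders that break off are then upper curves, while the plane itself does not degenerate.

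\begin{proof}[Proof of Proposition \ref{prop:transfer}]
Let $k=|K|$. Since $K$ acts faithfully on each of its eigenlines, there are a unit vector $e$ and a generator $c\in K$ with $ce=e^{2\pi i/k}e$. We let $c$ act on loops and curves by the substitution $t\mapsto t-1/k$.

\textbf{Step 1:} \emph{The Hamiltonian.} Start with a convex radial function of slope slightly greater than $1$. Its nonconstant orbits in the trivial sector form one copy of $Y$. This family contains a $K$-invariant orbit $x$, with a lift $\tilde x(t)$ that is a positive multiple of $e^{2\pi it}e$. Perturb by $K$-invariant Morse functions on the families of orbits. We obtain a $1/k$-periodic $H$, and we arrange that $x$ has strictly larger action than every other nonconstant orbit in the trivial sector.

For $m\mid k$, the orbit $x$ is the $m$-fold iterate of an orbit $x_m$ of period $1/m$. The orbit $x_m$ lies in the shortest family of its sector, and has the largest action in that family. Hence
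\begin{equation}\label{eq:xm}
|x_1|=-1,\qquad |x_m|\ge2a-1\quad\text{for }m>1.
\end{equation}

\textbf{Step 2:} \emph{The moduli space.} View $f$ as a map to $\{r\le4\}$ that sends $\partial\Sigma$ to $\{r=4\}$. Choose a smooth proper function $\rho:\Sigma\setminus\partial\Sigma\to[1,\infty)$. Choose a smooth $\beta\ge0$ with $\beta(s)=0$ for $s\le0$ and $\beta(s)=s$ for $s\ge1$. Put
$$R(\sigma,s)=\log\big(\rho(\sigma)+\beta(s)\big),\qquad R(\sigma,s)=\infty\ \text{ for }\sigma\in\partial\Sigma.$$
A \emph{datum} consists of a small $\hbar>0$, a finite-dimensional real representation $U$ of $K$, and the following smooth $K$-equivariant objects.
\begin{enumerate}
\item[(a)] A $C^\infty$-bounded family of compatible almost complex structures $J_{w,s,t}$ on $\{r\ge5\}$, for $w\in U$. They are standard near infinity and extend smoothly by $J^{R(\sigma,s)}$ to $\{r\le5\}$. They are independent of $s$ for $s\le0$, and converge exponentially to $J_{w,\infty,t}$ as $s\to\infty$.
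\item[(b)] A bounded map $\psi:U\to U$.
\item[(c)] Compactly supported $U$-valued functions $\varphi_0(s,t,p)$ and $\varphi_1(t,p)$, where $p\in\{r>5\}$, such that $\varphi_1$ vanishes near the graphs of the orbits.
\end{enumerate}
A \emph{configuration} is a tuple $(\sigma,w,v_0,\dots,v_N)$ with $\sigma\in\Sigma$, $w\in U$ and $N\ge0$, subject to four conditions.
\begin{enumerate}
\item[(i)] $v_0$ is a Floer plane for $J_{w,s,t}$ and $J^{R(\sigma,s)}$, with $v_0(-\infty)=f(\sigma)$. If $\sigma\in\partial\Sigma$, it is an upper curve and may have punctures.
\item[(ii)] $v_1,\dots,v_N$ are nontrivial upper cylinders for $J_{w,\infty,t}$, taken modulo translation. The input of $v_{i-1}$ is the output of $v_i$ and has negative action. The input of $v_N$ is $x$.
\item[(iii)] The decreasing function $s\mapsto\cA(v_0(s,\cdot))$ crosses $-\hbar$ at $s=0$. So either it equals $-\hbar$ there, or there is a puncture on $\{s=0\}$. Each alternative is a codimension one condition.
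\item[(iv)] $w=\psi(w)+F$, where
$$F=\int\varphi_0(s,t,v_0)\,ds\,dt+\sum_{i=0}^N\int\varphi_1(t,v_i)\,ds\,dt.$$
\end{enumerate}
In (iii) the action is defined with the global Liouville form. Let $\cM$ be the space of configurations. The group $K$ acts on it.

\textbf{Step 3:} \emph{$\cM$ is compact, and the same holds for a convergent sequence of data.} It suffices to treat a sequence of planes over interior points $\sigma_\nu$, since sequences of upper curves are handled as in Lemma \ref{lem:neck}. The energy is $-\cA(x)$, because $H$ does not depend on $s$. By (iii), the energy on $\{s\le0\}$ is $\hbar$. For small $\hbar$, the mean value inequality and monotonicity keep the disk $\{s\le-1\}$ inside $\{r<5\}$ and prevent bubbling there.

All the structures \eqref{eq:neck} preserve $\xi_{std}$ and send $\partial_r$ to a positive multiple of $R_\alpha$, so the usual bounds on Hofer energy hold. If $R_\nu=R(\sigma_\nu,s_\nu)\to\infty$, then all $s$-derivatives of $R$ tend to zero near $s_\nu$. On an interval of fixed length around $s_\nu$, our structure thus differs from $J^{R_\nu}$ only on a bounded piece in the middle of the neck, and by a term that tends to zero in $C^\infty$. The bubbling analysis for neck-stretching therefore applies on such intervals.

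We first show that the limit $v_0$ of the unshifted planes converges to an orbit of negative action. If $\sigma_\nu\to\partial\Sigma$, then $v_0$ is an upper curve, it is nonconstant by (iii), and the claim follows from \eqref{eq:energy}. Otherwise $v_0$ is a plane in $\widehat W$ of finite energy. For large $s$, it is close to a solution of zero energy and of action at most $-\hbar$. Such a solution is a nonconstant orbit of $H$, or a trivial cylinder in the neck. In the second case $v_0$ would remain in the neck for all large $s$, while climbing it at a speed bounded away from zero. This is impossible, because the neck has length $O(\log s)$.

The next piece of the limit starts at this orbit and lies in a region where $R\to\infty$. So it is an upper cylinder, and by \eqref{eq:energy} it ends at an orbit of negative action. Repeating the argument, we reach $x$. The integral $F$ passes to the limit by dominated convergence, since between consecutive pieces the curves are close to orbits, where $\varphi_1=0$. In particular the parameters $w_\nu$ are bounded, and (iv) holds in the limit.

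\textbf{Step 4:} \emph{For a suitable datum, $K$ acts freely on $\cM$ and all configurations are regular.} We use the following fact from \cite[\S4]{FHS}, whose proof is not affected by punctures. Take finitely many nontrivial upper cylinders for the same equation, no two of which are translates. Then each of them, say $v$, has a dense set of \emph{injective points}. These are points $(s,t)$ with $\partial_sv\ne0$ such that the pair $(t,v(s,t))$ is attained only once by all the cylinders together and lies on the graph of no orbit.

Suppose that $\zeta\in K$ fixes the parameter $w$ of a configuration, but not the configuration itself. We claim that some real-valued integral of the form $F$ distinguishes the configuration from its image under $\zeta$. If $\zeta v_0\ne v_0$, then by unique continuation they differ at a point mapped to $\{r>5\}$, and a suitable $\varphi_0$ works. Otherwise some $\zeta v_i$ is not a translate of $v_i$. For action reasons it is not a translate of any other $v_j$ either. Then take for $\varphi_1$ a bump function at the image of an injective point of $\zeta v_i$. This proves the claim.

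Start with $U=0$, and go through the subgroups $K'\subset K$ in order of decreasing size. Assume that no configuration is fixed by a subgroup properly containing $K'$. The $K'$-fixed configurations form a compact set, and each has stabilizer exactly $K'$. By the claim, $w$ and finitely many integrals distinguish each of them from its images under $K\setminus K'$. Append these integrals and their $K$-translates to $F$. This enlarges $U$ by copies of the regular representation. Let $J$ be independent of the new coordinates, and extend $\psi$ by zero. Then $\cM$ is unchanged, but now \emph{the parameter $w$ of every $K'$-fixed configuration has stabilizer exactly $K'$}. By Step 3, this property survives small changes of the datum.

Let $m=|K'|$. Every component of a $K'$-fixed configuration is $K'$-invariant, because a nontrivial cylinder is not periodic in $s$. So these configurations are the configurations with $t\in\R/\frac1m\Z$, input $x_m$ and $w\in U^{K'}$. Near a parameter with stabilizer $K'$, equivariance places no restriction on the data of this quotient problem. Variations of $J$ that are localized in $s$ make $v_0$ regular, together with its point constraint. Variations of $J_{w,\infty,t}$ at injective points do the same for $v_1,\dots,v_N$. Variations of $\hbar$ and $\psi$ make (iii) and (iv) transverse. By the Sard--Smale theorem, after a small perturbation the quotient configurations with $N$ cylinders and $j$ punctures form manifolds of dimension at most
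\begin{equation}\label{eq:dim}
\ell-1-|x_m|-N-(2a-2)j,
\end{equation}
and of dimension one less over $\partial\Sigma$. Here the index of $v_0$ is computed using $c_1(W)=0$.

For $m>1$, the number \eqref{eq:dim} is at most $\ell-2a<0$, by \eqref{eq:xm}. So there are no $K'$-fixed configurations, and by Step 3 this survives later perturbations. The last stage, $K'=1$, gives regularity.

\textbf{Step 5:} \emph{The boundary of $\cM$.} A configuration with a puncture has $N\ge1$ or $\sigma\in\partial\Sigma$. By \eqref{eq:dim}, it lies in a manifold of dimension at most $\ell-1-(2a-2)<0$. So there are no punctures. If $N\ge1$, the output of $v_N$ is then a nonconstant orbit in the trivial sector whose action is larger than that of $x$. There is no such orbit, so $N=0$.

By compactness, the planes over points near $\partial\Sigma$ lie in a fixed compact subset of $\{r>2\}$, where $J^{R(\sigma,s)}=J^\infty$. Hence $\cM$ is a compact $\ell$-manifold whose boundary is the part over $\partial\Sigma$. It is oriented by a choice in the orientation line of $x$. The generator $c$ multiplies this orientation by a global sign.

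Let $S=\partial\Sigma\times_YS^{2n-1}$. A plane in $\partial\cM$ has a unique lift to $\C^n\setminus0$ that is asymptotic to $\tilde x$. Evaluating the lift at $s=-\infty$ gives a map $ev:\partial\cM\to S$. It is $K$-equivariant, because $c\tilde x(t-1/k)=\tilde x(t)$.

We compute the degree of $ev$ at a point of $S$. Give up equivariance, and deform $F$ and $\psi$ to zero and $J$ to a generic structure independent of $w$ and $s$. No punctures appear in this one-parameter family, because $1-(2a-2)<0$. No breaking occurs, by the choice of $x$. So the degree is the count of planes with input $\tilde x$ through a point of $\C^n$. The orbit $\tilde x$ is a global maximum of a Morse function on the family $S^{2n-1}$, so it generates $H^{-1}(\widetilde C_1)$. By the proof of Lemma \ref{lem:model}(2), the count is $\pm1$, with the same sign at all points.

We may assume that $\partial\Sigma\ne\emptyset$. Since $ev$ is equivariant of degree $\pm1$, the group $K$ preserves the orientation of $\cM$. In $H_{\ell-1}(BK)$ we get
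$$[S/K]=\pm[\partial\cM/K]=0.$$
The left-hand side is the transfer of $f_*[\partial\Sigma]$.
\end{proof}

\subsection{The binary icosahedral group}
The group $SL_2(\F_5)$ has nine conjugacy classes. The two central classes have centralizer $G$. The four classes of order $5$ or $10$ have centralizer $\Z_{10}$. The three classes of orders $3$, $6$ and $4$ have centralizers $\Z_6$, $\Z_6$ and $\Z_4$.

\begin{proof}[Proof of Proposition \ref{prop:ico}]
Let $W$ be such a filling. Every $g\ne1$ has age $2$. By Proposition \ref{prop:rational}, $c_1(W)=0$ and $b_4(W)=8$. By Lemma \ref{lem:neck}, all rigid cylinders between orbits of negative action miss $W$. So Lemma \ref{lem:model} computes $HF^*_+(b)$ and $HF^*(-b,b)$. Take $b$ large, and let $\varrho$ be the total rank of $\delta$ over $\F_5$. We prove two incompatible bounds.

\textbf{Step 1:} $\varrho\ge5$. We have $HF^3_+(b)=\Z^8$ and $HF^4_+(b)=0$. So $HF^4(b)$ is the cokernel of $\delta:\Z^8\to H^4(W)$, which is finite. Let $T$ be the cokernel of the induced map $\bar\delta:\Z^8\to H^4(W)/\text{torsion}$. Consider \eqref{eq:rfh}:
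$$HF^4(-b)\xrightarrow{\ i_4\ }HF^4(b)\to HF^4(-b,b)\to HF^5(-b)\xrightarrow{\ i_5\ }HF^5(b).$$
The complex $CF^*(-H)$ is dual to $CF^{8-*}(H)$. So $HF^4(-b)$ is finite, and its image in $H^4(W)$ is torsion. Hence the cokernel of $i_4$ surjects onto $T$. The sequence dual to \eqref{eq:les} reads
$$H_4(W)\to\mathrm{Hom}(\Z^8,\Z)\to HF^5(-b)\to H^5(W,Y).$$
Its first map is the transpose of $\bar\delta$, whose cokernel has order $|T|$. Since $i_5$ factors through $H^5(W,Y)$, the kernel of $i_5$ contains a subgroup of order $|T|$. Thus $|T|^2$ divides the order of $HF^4(-b,b)$.

For $i>0$, the $5$-part of $H_i(Z(g))$ has order at most $5$, and it is trivial unless $5$ divides $|Z(g)|$. This happens for six classes. By Lemma \ref{lem:model}(3), the $5$-part of $T$ has order at most $5^3$. So $\bar\delta$ has rank at least $8-3$ modulo $5$.

\textbf{Step 2:} $\varrho\le4$. We now work over $\F_5$. Let $H$ be convex and such that $H'_t=5H_{5t}$ is nondegenerate. Let $B=\F_5[u]\langle\theta\rangle$ be the cohomology ring of $\Z_5$, and put $\widehat B=\F_5((u))\langle\theta\rangle$. The $\Z_5$-equivariant Floer complex of $H'$ is $CF(H')\otimes B$. Its differential is the Floer differential plus terms that raise the degree in $B$. The Tate complex is $CF(H')\otimes\widehat B$. The main theorem of \cite{SZ} says that the Tate cohomology of $H'$ in an action window $5I$ is isomorphic to $HF^*(H)^I\otimes\widehat B$. So passing to Tate cohomology doubles all dimensions, when these are taken over $\F_5((u))$.

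The rank of a connecting map is determined by the dimensions of the three terms of its exact sequence. Hence the Tate connecting map $\hat\delta$, which takes values in $H^*(W)\otimes\widehat B$, has rank $2\varrho$. Using the window that contains the orbits of negative action and the minimum, we see in the same way that the $H^0$-component of $\hat\delta$ vanishes if that of $\delta$ does.

By Lemma \ref{lem:neck}, the equivariant complex $C(H')\otimes B$ splits into sectors. If $g$ is not a fifth power, then $\Z_5$ permutes the orbits in the sector $(g)$ freely, and the action spectral sequence shows that this sector has no Tate cohomology. This leaves the trivial sector and the four sectors of orders $2$, $3$, $4$ and $6$. By Lemma \ref{lem:model}(1), the ordinary cohomology of these five sectors in positive degrees is $\F_5^4$, placed in degree $3$.

By homological perturbation, replace each of these sectors, and the Morse complex of $W$, by its cohomology. Then $\hat\delta$ is induced by an $\F_5[u]$-linear map of degree one that does not lower the degree in $B$. Such a map sends $H^j(C_{(g)})\otimes B$ into $H^{\le j+1}(W)\otimes B$. Since $H^1(W)=0$, all terms with $j\le0$ map into $H^0(W)\otimes B$. So the image of $\hat\delta$ has dimension at most $8$ modulo $H^0(W)\otimes\widehat B$.

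In particular $2\varrho\le10$. Since $\dim H^*(W)\ge9$, the map $\delta$ is not onto. Its image is an ideal, so its $H^0$-component vanishes. Then the $H^0$-component of $\hat\delta$ vanishes too, and $2\varrho\le8$. This contradicts Step 1.
\end{proof}

\section{Beyond terminal singularities}
In this section we prove Theorem \ref{thm:exist}. The total space of $\cO(-k)$ carries an exact semipositive form that degenerates only along the zero section. We add the real part of a holomorphic $2$-form, which shrinks the kernel to a foliation of $\CP^2$. Holomorphic $2$-forms are used in a similar way to perturb away curves in \cite{LP}. We then need an exact form that is positive on the leaves, and we obtain it from Sullivan's duality argument \cite{Su}.

Let $d=k-2\ge2$. Let $\vartheta$ be the contraction of $dz_0\wedge dz_1\wedge dz_2$ with the Euler field and with
$$z_1^d\partial_{z_0}+z_2^d\partial_{z_1}+z_0^d\partial_{z_2}.$$
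This $1$-form is homogeneous of weight $k$ and vanishes on the Euler field. In a chart $z=z_0(1,x,y)$ it is $\vartheta=w\gamma$, where $w=z_0^k$ and $\gamma$ is a polynomial $1$-form in $x$ and $y$. Since $w$ is a fiber coordinate on $\cO(-k)$, the form $\vartheta$ is holomorphic on the whole total space.

The forms $\gamma$ define Jouanolou's foliation of $\CP^2$, which has no invariant algebraic curve \cite{J}. At each singular point the eigenvalues are proportional to $de^{\pm2\pi i/3}-1$. Their ratio is not real, so all singularities are hyperbolic. A foliation of $\CP^2$ with these two properties has no nonzero positive closed $(1,1)$-current $T$ with $T\wedge\gamma=0$; see \cite[Theorem 3.1]{DS}.

\begin{proposition}\label{prop:eta}
There is an exact $2$-form $\eta$ on $\CP^2$ such that $\eta(v,iv)>0$ for every nonzero tangent vector $v$ with $\gamma(v)=0$. This includes all nonzero tangent vectors at the singular points.
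\end{proposition}
\begin{proof}
The unit vectors with $\gamma(v)=0$ form a compact set. A probability measure $\mu$ on this set defines a nonzero positive current $T_\mu(\tau)=\int\tau(v,iv)\,d\mu$ with $T_\mu\wedge\gamma=0$. So $T_\mu$ is not closed. The boundaries $\partial T_\mu$ therefore form a compact convex set of currents that does not contain $0$. By the Hahn--Banach theorem, there is a smooth $1$-form $\nu$ with $T_\mu(d\nu)>0$ for all $\mu$. Put $\eta=d\nu$, and take Dirac measures for $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $\pi:\cO(-k)\to\CP^2$ be the projection and $E$ the zero section. The function $\rho=|z|^{2k}=|w|^2(1+|x|^2+|y|^2)^k$ is smooth on $\cO(-k)$. Put $\lambda_0=\frac i2(\bar\partial-\partial)\rho$. Then $d\lambda_0=i\partial\bar\partial\rho$ is K\"ahler away from $E$, and along $E$ it is a positive multiple of $i\,dw\wedge d\bar w$. The boundary of $W=\{\rho\le1\}$ is convex, and $\lambda_0$ induces $\xi_{std}$ on $\partial W=S^5/\Z_k$.

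Let $\chi$ be a cutoff function that equals $1$ on $\{\rho\le\frac13\}$ and $0$ on $\{\rho\ge\frac23\}$. With $\eta=d\nu$ as in Proposition \ref{prop:eta}, put
$$\lambda=\lambda_0+\chi\cdot(\tau\re\vartheta+\epsilon\,\pi^*\nu).$$
Fix $\tau>0$ so small that $d\lambda$ is symplectic on $\{\frac13\le\rho\le1\}$ for all small $\epsilon$. On $\{\rho\le\frac13\}$ we have $d\lambda=\omega+\epsilon\,\pi^*\eta$, where $\omega=d\lambda_0+\tau\re d\vartheta$. Since $d\vartheta$ has type $(2,0)$, we have $\omega(v,iv)=d\lambda_0(v,iv)$. So $\omega$ tames the complex structure away from $E$. In particular $\omega^3\ge0$, with strict inequality away from $E$. By compactness, it remains to show that every $p\in E$ has a neighborhood on which $d\lambda$ is nondegenerate for all small $\epsilon>0$.

Suppose that $\gamma$ vanishes at $p$. Then $\eta$ tames the complex structure of $\CP^2$ near $p$. The form $\omega$ is semipositive, and it is positive on the fibers. So $d\lambda$ tames the complex structure near $p$ for all $\epsilon>0$.

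Suppose that $\gamma$ does not vanish at $p$. At $p$ we have $d\vartheta=dw\wedge\gamma$, and hence
$$\omega^2\wedge\pi^*\eta=\tfrac{\tau^2}{2}\,(i\,dw\wedge d\bar w)\wedge(i\,\gamma\wedge\bar\gamma)\wedge\pi^*\eta>0,$$
because $\eta$ is positive on $\ker\gamma$. Therefore
$$(d\lambda)^3=\omega^3+3\epsilon\,\omega^2\wedge\pi^*\eta+O(\epsilon^2)$$
is positive on a fixed neighborhood of $p$ for all small $\epsilon>0$. Thus $(W,\lambda)$ is an exact filling.
\end{proof}

Lines in the zero section of $\cO(-k)\to\CP^{n-1}$ have expected complex dimension $2n-3-k$. This is negative exactly when $k\ge2n-2$, which for $n=3$ is the range of Theorem \ref{thm:exist}. This suggests the following question, of which we have settled only the cases $k<n$ and $n=3$, $k\ge4$.

\begin{question}
Let $n\ge3$ and $k\ge2$, and let $\Z_k$ act by scalars. Is $(S^{2n-1}/\Z_k,\xi_{std})$ exactly fillable if and only if $k\ge2n-2$?
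\end{question}

\begin{thebibliography}{99}
\bibitem{BEHWZ} F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki and E. Zehnder, \emph{Compactness results in symplectic field theory}, Geom. Topol. 7 (2003).
\bibitem{BO} F. Bourgeois and A. Oancea, \emph{An exact sequence for contact- and symplectic homology}, Invent. Math. 175 (2009).
\bibitem{CFO} K. Cieliebak, U. Frauenfelder and A. Oancea, \emph{Rabinowitz Floer homology and symplectic homology}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).
\bibitem{DS} T.-C. Dinh and N. Sibony, \emph{Some open problems on holomorphic foliation theory}, arXiv:1807.05640.
\bibitem{FHS} A. Floer, H. Hofer and D. Salamon, \emph{Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. 80 (1995).
\bibitem{GN} P. Ghiggini and K. Niederkr\"uger-Eid, \emph{On the symplectic fillings of standard real projective spaces}, arXiv:2011.14464.
\bibitem{GZ} F. Gironella and Z. Zhou, \emph{Exact orbifold fillings of contact manifolds}, arXiv:2108.12247.
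\bibitem{J} J.-P. Jouanolou, \emph{\'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. 708, Springer, 1979.
\bibitem{LP} J. Lee and T. Parker, \emph{A structure theorem for the Gromov--Witten invariants of K\"ahler surfaces}, J. Differential Geom. 77 (2007).
\bibitem{McD} D. McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. 103 (1991).
\bibitem{McL} M. McLean, \emph{Reeb orbits and the minimal discrepancy of an isolated singularity}, Invent. Math. 204 (2016).
\bibitem{MR} M. McLean and A. Ritter, \emph{The McKay correspondence for isolated singularities via Floer theory}, J. Differential Geom. 124 (2023).
\bibitem{Sch} M. Schlessinger, \emph{Rigidity of quotient singularities}, Invent. Math. 14 (1971).
\bibitem{Se} P. Seidel, \emph{Connections on equivariant Hamiltonian Floer cohomology}, Comment. Math. Helv. 93 (2018); arXiv:1612.07460.
\bibitem{SZ} E. Shelukhin and J. Zhao, \emph{The $\Z/p\Z$-equivariant product-isomorphism in fixed point Floer cohomology}, J. Symplectic Geom. 19 (2021); arXiv:1905.03666.
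\bibitem{Su} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).
\bibitem{Wolf} J. A. Wolf, \emph{Spaces of constant curvature}, 6th ed., AMS Chelsea, 2011.
\bibitem{Z0} Z. Zhou, \emph{Symplectic fillings of asymptotically dynamically convex manifolds I}, J. Topol. 14 (2021).
\bibitem{Z1} Z. Zhou, \emph{$(\RP^{2n-1},\xi_{std})$ is not exactly fillable for $n\ne2^k$}, Geom. Topol. 25 (2021); arXiv:2001.09718.
\bibitem{Z2} Z. Zhou, \emph{On fillings of contact links of quotient singularities}, arXiv:2208.06086.
\end{thebibliography}
\end{document}
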